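# A uniform entropy gap for incompressible surfaces in hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let h be the volume entropy of a closed incompressible surface in a complete hyperbolic 3-manifold, and let δ be the critical exponent of its fundamental group. We prove that h ≤ δ − c(δ−1)²⁶ for an absolute constant c > 0. No assumption is made on curvature, genus or injectivity radius, and the group need not be quasi-Fuchsian. In dimension n there is a similar gap for δ > (n−1)/2, and this threshold is sharp.

## 1. Introduction

Fix n ≥ 3 and put d = n−1. Let S be a closed orientable surface of genus at least 2, with a Riemannian metric or any other geodesic metric inducing its topology. Let S → M be a π₁-injective 1-Lipschitz map to a complete hyperbolic n-manifold. The main example is an incompressible immersion with its induced metric.

Write Γ = π₁S and lift the map to f: Σ → ℍⁿ. Fix o ∈ Σ and put

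ô = f(o), |γ|_Σ = dist_Σ(o, γo), |γ| = dist(ô, γô).

The *entropy* h and the *critical exponent* δ are the exponential growth rates of #{γ : |γ|_Σ ≤ R} and #{γ : |γ| ≤ R}. Clearly h ≤ δ ≤ d.

If S is negatively curved, dist(f(c(0)), f(c(t)))/t converges to a constant I ≤ 1 for Bowen–Margulis almost every geodesic c. This constant is the *geodesic stretch*.

### Previous results

Let n = 3 and let Γ be quasi-Fuchsian.

- For embedded negatively curved surfaces, Glorieux [G] proved h ≤ Iδ, with equality exactly when the two marked length spectra are proportional. He deduced that h = δ only for totally geodesic surfaces. For Fuchsian Γ he proved this last statement without a curvature assumption.
- Kao [K] treated negatively curved immersions, and Sanders [S] treated minimal surfaces.
- Fricker and Furman [FF] showed that proportionality of the spectra forces Γ to be Fuchsian.
- Curvature assumptions can now be avoided. Cantrell and Tanaka [CT] prove the stretch inequality and its equality case for general hyperbolic metrics on a hyperbolic group. Moreover, a quasi-Fuchsian length function satisfies the smoothing inequality of surface metrics only if it is Fuchsian; see Brody–Reyes [BR, Prop. 1.8] and Martínez-Granado–Thurston [MT, Ex. 2.17].

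These results give h < δ for each individual surface in a non-Fuchsian quasi-Fuchsian manifold. They do not bound δ − h from below.

The uniform bounds below 2 that I know concern special classes. The log(2k−1) theorem [ACCS] says that a π₁-injective bouquet of circles in a hyperbolic 3-manifold has entropy at most 1; see [BM] for this point of view. The area estimates of [MSW] give h ≤ 4/√7 for stable minimal surfaces.

### New results

**Theorem A.** There is cₙ > 0, depending only on n, such that whenever δ ≥ (n−1)/2,

$$h\le \delta-c_n\Big(\delta-\frac{n-1}{2}\Big)^{26}.$$

In particular, every closed incompressible surface in every complete hyperbolic 3-manifold has entropy at most 2 − c, for an absolute constant c > 0.

The inequality h ≤ Iδ is also strengthened.

**Theorem B.** If S is negatively curved, then

$$h\le I\cdot\min\Big\{\delta,\ \frac{n-1}{2}+C_n\big(I^{-1}-1\big)^{1/26}\Big\}.$$

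Both follow from a counting theorem. Call γ *η-undistorted* if |γ|_Σ ≤ (1+η)|γ|, and set

$$\omega(\eta)=\limsup_{R\to\infty}\frac1R\log\#\{\gamma\ \ \eta\text{-undistorted}:\ |\gamma|\le R\}.$$

**Theorem C.** For every η > 0 we have ω(η) ≤ (n−1)/2 + Cₙη^{1/26}.

The threshold (n−1)/2 cannot be lowered. For n = 3, totally geodesic surfaces show this. For n ≥ 4 there is a whole interval with no gap.

**Theorem D.** Let n ≥ 4 and 1 < s < (n−1)/2. There is a sequence of Riemannian surfaces and maps as above, with convex cocompact groups, for which h → s and δ → s.

I do not expect the exponent 26 to be optimal. For n = 3 it cannot be smaller than 1, because pleated surfaces have h = 1.

**Method.** Curves in Σ with linked endpoints must intersect. Hence linked geodesics of ℍⁿ that are closely followed by curves of Σ must nearly intersect. Section 2 turns this into a trade-off between forward and backward branching. We then count the undistorted elements once forwards and once backwards, and multiply the two bounds.

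Linked geodesics are also the tool of [FF]. The use of outer edges in Section 2 is inspired by Perles' arguments for convex geometric graphs (see [FJ]). The covering of nearly straight sets is in the spirit of [MV].

## 2. A lemma on ordered graphs

Let F ⊂ A × B be a finite bipartite graph whose vertex set A ⊔ B is linearly ordered. Two edges *meet* if they share an endpoint or if their endpoints alternate in the order. Let κ > 0, and suppose that each vertex v carries a point x_v ∈ ℝᵈ such that

$$|(x_a-x_{a'})\wedge(x_b-x_{b'})|\le\kappa^2\quad\text{whenever }(a,b)\text{ and }(a',b')\text{ meet.}\tag{1}$$

Call (0,d), (1,1), (d,0) the *pure* types, and (0,1), (1,0) the *deficient* types. An *i-plane* is an affine subspace of ℝᵈ of dimension i.

**Lemma 1.** Each edge can be given one of these five types so that the following holds for every type (i,j).

- For fixed a, the points x_b with (a,b) of type (i,j) lie within 8κ of a union of four i-planes.
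- For fixed b, the points x_a with (a,b) of type (i,j) lie within 8κ of a union of four j-planes.

For pure types, one plane suffices in each statement.

*Proof.* For adjacent vertices v, w, let O(v,w) consist of w and all neighbours of v beyond w. These are the neighbours u ≥ w if v < w, and the neighbours u ≤ w if w < v. Define k(v,w) as follows:

- k(v,w) = 0 if x(O(v,w)) does not contain three points at mutual distances at least κ;
- otherwise, k(v,w) = 1 if x(O(v,w)) lies within κ of a union of two lines;
- otherwise, k(v,w) = 2.

Let w, w′ be neighbours of v. The following facts and their mirror images are immediate from the order.

**(M1)** If v < w < w′, every edge uw with u ∈ O(w,v) meets vw′.

**(M2)** If w′ < v < w, one of two alternatives holds.

- (α) Every u′ ∈ O(w′,v) satisfies u′ < w. Then each such edge u′w′ meets every edge vw″ with w″ ≥ w.
- (β) Some u′ ∈ O(w′,v) satisfies u′ > w. Then every edge uw with u ∈ O(w,v) meets vw′ (if u > w′) or u′w′ (if u < w′).

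We prove three claims about a fixed vertex v.

**(a)** *The x_w with k(v,w) = 0 lie within κ of four points. Those with k(v,w) ≤ 1 lie within κ of four lines.*

On each side of v, take the nearest neighbour w with the stated property. All the others on that side belong to O(v,w). The image of O(v,w) lies within κ of two points, or of two lines, respectively.

**(b)** *The x_w with k(w,v) = 2 form a set of diameter at most κ.*

Let w, w′ be neighbours of v with |x_w − x_{w′}| > κ. By (M1) and (M2), after possibly exchanging w and w′, every edge uw with u ∈ O(w,v) meets one of at most two fixed edges u′w′. By (1), x_u is then within κ of the line through x_{u′} parallel to x_w − x_{w′}. Hence k(w,v) ≤ 1.

**(c)** *The x_w with k(w,v) ≥ 1 lie within 8κ of one line.*

Suppose that edges u₁w and u₂w, with |x_{u₁} − x_{u₂}| ≥ κ, both meet an edge u′w′, where w′ is in the same part as w. Subtracting two instances of (1) gives

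|(x_{u₁} − x_{u₂}) ∧ (x_w − x_{w′})| ≤ 2κ².

So x_{w′} is within 2κ of the line through x_w parallel to x_{u₁} − x_{u₂}.

Now take three neighbours w₁, w₂, w₃ of v with k(w_l,v) ≥ 1. Up to symmetry there are three cases.

- If v < w₁ < w₂ < w₃, apply the observation at w₁, using (M1).
- If w₃ < v < w₁ < w₂ and (α) holds for w₃, w₁, apply it at w₃.
- If w₃ < v < w₁ < w₂ and (β) holds, take three elements of O(w₁,v) with κ-separated images. Two of the corresponding edges meet the same edge at w₃, and both meet vw₂ by (M1). Apply the observation at w₁.

In every case the three points lie within 2κ of a line.

Let p, p′ realize the diameter of the set in (c), and let z be another point of it. Relative to a line within 2κ of all three, the normal components of p′−p and z−p have length at most 4κ. Since |z−p| ≤ |p′−p|, we get |(p′−p) ∧ (z−p)| ≤ 8κ|p′−p|. Thus z is within 8κ of the line pp′, which proves (c).

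Give (a,b) the first type in this table that applies.

| Condition | Type | Justification |
|---|---|---|
| k(b,a) = 2 | (0,d) | (b) |
| k(a,b) = 2 | (d,0) | (b) |
| k(a,b) = k(b,a) = 1 | (1,1) | (c) |
| k(a,b) = 0 | (0,1) | (a) |
| k(b,a) = 0 | (1,0) | (a) |

This proves the lemma. ∎

## 3. Proof of Theorem C

Let T be large in terms of n, and put **θ = e^{−2T}**. Constants C, c and implied constants depend only on n. Constants K may depend on S, f, η and T, but not on γ or R. They will disappear when we take growth rates.

### 3.1. A cover of the unit tangent bundle

Let U ⊂ T¹ℍⁿ be the set of vectors based within distance 1 of f(Σ). The group Γ is residually finite, and it acts properly and cocompactly on U. So it has a finite-index normal subgroup whose nontrivial elements move all these base points by more than 10.

Every γ is an element of this subgroup times one of finitely many coset representatives. With finitely many exceptions, if γ is η-undistorted then the first factor is 2η-undistorted. It therefore suffices to prove Theorem C for the subgroup, which we rename Γ.

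Give T¹ℍⁿ the Sasaki metric. The geodesic flow φ_s is C-Lipschitz for |s| ≤ 3. Let P(v) be the open θ-neighbourhood of φ_{[−1,1]}v. Its volume is comparable to θ^{2d}.

Choose a maximal Γ-invariant set 𝒩 ⊂ U whose tubes P(q) are pairwise disjoint. The tubes of a single orbit in U are disjoint. So by maximality, for each v ∈ U the tube P(v) meets some P(q) with q ∈ 𝒩. Then dist(φ_s v, q) < C₀θ for some |s| ≤ 2.

Say that q ∈ 𝒩 *covers* a vector v if dist(φ_s v, q) < 2C₀θ for some |s| ≤ 2. We have:

**(N1)** For each v ∈ U, a single q covers all vectors within cθ of v.

**(N2)** For each v and Λ ≥ 1, at most C(n,Λ) elements q cover some vector within Λθ of v.

For (N2), the tubes of these q are disjoint and lie in the C(n,Λ)θ-neighbourhood of φ_{[−3,3]}v. Now compare volumes.

### 3.2. Chords

An auxiliary hyperbolic structure on S compactifies Σ to a closed disc with boundary S¹. Choose g₀ ∈ Γ acting loxodromically on ℍⁿ, and let ξ₊, ξ₋ be its attracting and repelling points in S¹.

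Each a ∈ Γξ₊ ∪ Γξ₋ is the attracting point of a conjugate of g₀^{±1}. Let â ∈ ∂ℍⁿ be the attracting point of that element. This is well defined, since two elements with the same attracting point in S¹ have a common positive power. It is also equivariant.

Concatenating translates of [o, g₀^{±1}o] gives rays in Σ from o to ξ_±. Their f-images stay within K of the corresponding geodesic rays from ô, and progress along them at a linear rate.

Let |γ| be large. Choose ξ, ξ′ ∈ {ξ₊, ξ₋} so that the angle at ô between $\hat\xi$ and γô, and the angle between $\hat\xi'$ and γ⁻¹ô, are at least 1/K. Define:

- the *chord* e_γ = (ξ, γξ′);
- the curve c_γ in Σ from ξ to γξ′, made of the reversed ray to ξ, a minimizing segment [o, γo], and the γ-translate of the ray to ξ′;
- the unit-speed geodesic ℓ_γ in ℍⁿ from $\hat\xi$ to $\gamma\hat\xi'$.

By the angle conditions, the broken geodesic $\hat\xi,\ \hat o,\ \gamma\hat o,\ \gamma\hat\xi'$ is a uniform quasi-geodesic. So ℓ_γ exists and lies within K of it.

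Parametrize ℓ_γ so that ℓ_γ(0) is on the horosphere about $\hat\xi$ through ô. Let ℓ_γ(R_γ) be on the horosphere about $\gamma\hat\xi'$ through γô. These two points are within K of ô and γô, so |R_γ − |γ|| ≤ K.

Fix ξ, ξ′ and a large R. Let 𝒢 be the finite set of η-undistorted γ with these choices of ξ, ξ′ and with R_γ ∈ [R, R+θ²]. It suffices to bound the exponential growth rate of #𝒢 in R.

### 3.3. Good times

Let γ ∈ 𝒢. Parametrize c_γ by arclength λ, with the middle segment corresponding to [0,L], where L = |γ|_Σ. Let ℓ_γ(u(λ)) be the nearest point of ℓ_γ to f(c_γ(λ)), and let r(λ) be the distance between them. Put ψ = tanh r and

$$D_\gamma(t)=\sup_\lambda\frac{\psi(\lambda)}{\cosh(u(\lambda)-t)}.$$

In the Klein model centred at ℓ_γ(t), this quotient is exactly the Euclidean distance from f(c_γ(λ)) to the diameter ℓ_γ. Call t ∈ [0,R] *good* for γ if D_γ(t) ≤ θ³, and *bad* otherwise. The function u is onto ℝ, so at a good time the tangent vector ℓ′_γ(t) lies in U.

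**Lemma 2.** $\int_0^R D_\gamma(t)^2\,dt\le 12\eta R+K.$

*Proof.* Since f is 1-Lipschitz, r′² + cosh²(r)u′² ≤ 1 almost everywhere. Hence

$$u'\le\sqrt{(1-r'^2)(1-\psi^2)}\le1-\tfrac12(r'^2+\psi^2).$$

We have L ≤ (1+η)R + K and u(L) − u(0) ≥ R − K. Therefore

$$\int_0^L(r'^2+\psi^2)\,d\lambda\le2\eta R+K.$$

The function ψ² sech²(u−t) tends to 0 as λ → ±∞. Since |ψ′| ≤ |r′| and |u′| ≤ 1, integrating its derivative gives

$$D_\gamma(t)^2\le3\int_{\mathbb R}(r'^2+\psi^2)\operatorname{sech}^2(u-t)\,d\lambda .$$

Integrate over t ∈ [0,R]. As ∫sech² = 2, the range 0 ≤ λ ≤ L contributes at most 12ηR + K. On the two remaining rays we have u ≤ K − |λ|/K and u ≥ R − K + (λ−L)/K respectively, so they contribute at most K. ∎

### 3.4. Types of chords

For q ∈ 𝒩, let F_q be the set of chords g e_γ, with g ∈ Γ and γ ∈ 𝒢, such that q covers gℓ′_γ(t) at some good time t for γ. This set is finite by properness, and F_{gq} = gF_q.

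Use Klein coordinates (y, yₙ) ∈ ℝᵈ × ℝ in which q is the upward vector at the origin. If (a,b) ∈ F_q, then $\hat a$ and $\hat b$ are within Cθ of the south and north poles respectively. So F_q is a bipartite graph. For a vertex v, let θx_v be the y-coordinate of $\hat v$, so that |x_v| ≤ C. Order the vertices by cutting S¹ at any point that is not a vertex.

We verify (1) with κ = Cθ. Let (a,b) = g e_γ as above. The point gℓ_γ(t) is within distance 3 of the origin, so the change between the two Klein models is C-Lipschitz on the closed ball. Hence the whole curve f(gc_γ) lies within Euclidean distance Cθ³ of the segment $[\hat a,\hat b]$. The last coordinates of $\hat a$ and $\hat b$ are ∓1 + O(θ²). So every point of the curve satisfies

$$y=\frac{1-y_n}{2}\,\theta x_a+\frac{1+y_n}{2}\,\theta x_b+O(\theta^3).$$

If two chords have alternating endpoints, their curves intersect in the disc Σ. At the image of an intersection point,

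$$\frac{1-y_n}{2}(x_a-x_{a'})+\frac{1+y_n}{2}(x_b-x_{b'})=O(\theta^2).$$

One of the two coefficients is at least 1/2. Wedging with the vector in the other term gives (1). For chords that share an endpoint, (1) is trivial.

Apply Lemma 1 to one q in each Γ-orbit and transport the result by Γ. This is possible because Γ acts freely on 𝒩. Thus **the type of ge in F_{gq} equals the type of e in F_q.**

Now take upper half-space coordinates with $\hat\xi=\infty$ and ô at height 1. Then ℓ_γ(t) = (z_γ, e^{−t}) for some z_γ ∈ ℝᵈ. Let H(q) be the height of the base point of q. If q covers ℓ′_γ(t), then H(q) ≤ Ce^{−t}.

**Lemma 3.** Fix q and a type (i,j). The points z_γ for which e_γ is an edge of F_q of this type lie within Cθ²H(q) of four i-planes. One plane suffices if the type is pure.

*Proof.* All these edges have the first vertex ξ. By Lemma 1, the y-coordinates of their second endpoints lie within Cθ² of the stated number of i-planes. They also satisfy |y| ≤ Cθ.

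The map from y to z is stereographic projection of (y, √(1−|y|²)) from $\hat\xi$, followed by a similarity of ratio H(q). Since $\hat\xi$ is near the south pole, its first two derivatives are at most CH(q) on |y| ≤ 1/2. On |y| ≤ Cθ it is therefore within Cθ²H(q) of a CH(q)-Lipschitz affine map. ∎

### 3.5. Words

Let m = ⌊R/T⌋, and consider the blocks J_k = [(k−1)T, kT] for 1 ≤ k ≤ m. For each γ ∈ 𝒢 we give J_k a label (i_k, j_k).

If J_k contains a bad time, call it *bad* and label it (d,d). Otherwise, consider the types of e_γ in the graphs F_q, for all q that cover ℓ′_γ(t) for some t ∈ J_k. By (N1), every t ∈ J_k contributes at least one type.

- If just one type occurs and it is pure, call the block *pure* and use this type as its label.
- Otherwise call the block *mixed*. Either a deficient type occurs, or two different pure types occur. In both cases there is (i,j) ∈ {(0,1), (1,0)} such that some occurring type has first entry at most i, and some occurring type has second entry at most j. Use this (i,j) as the label.

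Adjacent pure blocks have the same label, because they share an endpoint.

Let W be a word of labels arising in this way, and let 𝒢_W ⊂ 𝒢 be the set of elements with this word. Let p be its number of mixed blocks and ν its number of bad blocks. The pure blocks form at most p+ν+1 maximal runs, each with a constant label.

Since D_γ(t′) ≥ e^{−|t−t′|}D_γ(t), each bad block contributes at least cθ⁶ to the integral in Lemma 2. Hence

$$\nu\le Ce^{12T}\eta R+K.\tag{2}$$

**Lemma 4.** We have

$$\#\mathcal G_W\le K\,(CT)^{p+\nu}\exp\Big(Ce^{-T}R+T\sum_k i_k\Big).$$

The same bound holds with j_k in place of i_k.

*Proof.* Let N(s) be the least number of subsets X ⊂ 𝒢_W with diam z(X) ≤ θe^{−s} needed to cover 𝒢_W. Each ℓ_γ(0) is within K of ô, so N(T) ≤ K. Each γô is within K of (z_γ, e^{−R}), so properness gives #𝒢_W ≤ K·N((m+1)T). We also have

$$\operatorname{dist}(\ell'_\gamma(t),\ell'_{\gamma'}(t))\le Ce^t|z_\gamma-z_{\gamma'}|.\tag{3}$$

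We use the label of J_k to bound the growth of N on the *next* interval [kT, (k+1)T].

*Bad blocks, and pure runs with i = d.* Euclidean subdivision gives N(s+s′) ≤ Ce^{ds′}N(s) for s′ ≥ 0. We apply this once to each bad block and once to each entire run.

*Mixed blocks.* Let diam z(X) ≤ θe^{−kT}. By (3) and (N2), at most CT elements q cover a vector ℓ′_γ(t) with γ ∈ X and t ∈ J_k. Here one applies the volume comparison of (N2) to each unit time interval. Each such q has H(q) ≤ Ce^{−(k−1)T}.

For every γ ∈ X, the chord e_γ has a type with first entry at most i_k in one of these F_q. By Lemma 3, z(X) lies within

Cθ²e^{−(k−1)T} = Cθe^{−(k+1)T}

of at most CT planes of dimension at most i_k. Therefore N((k+1)T) ≤ CT e^{i_kT}N(kT).

*Pure runs with i ∈ {0,1}.* Let J_k belong to the run and let s ∈ [kT, (k+1)T]. Let diam z(X) ≤ ρ, where ρ = θe^{−s}, and put t = s − T ∈ J_k.

By (3), the vectors ℓ′_γ(t) with γ ∈ X are within Cθe^{−T} ≤ cθ of each other. By (N1), a single q covers them all. Their chords all have the same pure type in F_q. By Lemma 3, z(X) lies within Cθ²e^{−t} = Ce^{−T}ρ of one i-plane.

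If i = 1, bisect the projection of z(X) to this line. In either case X is a union of 2^i sets whose images have diameter at most e^{−μ}ρ, where e^{−μ} = 1/2 + Ce^{−T}. So N(s+μ) ≤ 2^iN(s). Iterating, the growth of N over a run of l blocks is at most

$$2^{\,i(lT/\mu+1)}\le2\exp\big((1+Ce^{-T})\,i\,lT\big).$$

Multiplying these estimates proves the first bound.

For the second bound, use the chords γ⁻¹e_γ = (γ⁻¹ξ, ξ′), which share their second endpoint. By equivariance of the types, the same word W describes them.

Take upper half-space coordinates with $\hat\xi'=\infty$ and ô at height e^{R−mT}. Put t* = mT − t. Since R_γ ∈ [R, R+θ²], the point γ⁻¹ℓ_γ(t) has height e^{−t*+O(θ²)}. This adds a harmless O(θ²) to (3). Lemma 3 holds in these coordinates with j in place of i, by the second statement of Lemma 1. The same argument, with the blocks in reverse order, gives the second bound. ∎

### 3.6. Conclusion

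Since d ≥ 2, pure blocks have i+j ≤ d and mixed blocks have i+j = 1 ≤ d−1. Bad blocks have i+j = 2d. Hence Σ(i_k + j_k) ≤ dm − p + dν. The geometric mean of the two bounds in Lemma 4 gives

$$\#\mathcal G_W\le K\,e^{(d/2+Ce^{-T})R}\;\zeta^{\,p+\nu}\;e^{(d+1)T\nu/2},\qquad \zeta=CTe^{-T/2}.$$

A word is determined by the positions of its non-pure blocks, one of three labels for each of them, and one of three labels for each pure run. Therefore

$$\sum_W\zeta^{\,p+\nu}\le3(1+9\zeta)^m\le3\exp(Ce^{-T/2}R).$$

Summing over W and using (2), we obtain

$$\omega(\eta)\le\frac d2+Ce^{-T/2}+CTe^{12T}\eta .$$

For η small in terms of n, choose T so that η = e^{−13T}. This gives ω(η) ≤ d/2 + Cη^{1/26}. For the remaining η, the bound follows from ω ≤ d after increasing C. ∎

## 4. Proofs of Theorems A and B

*Proof of Theorem A.* If |γ|_Σ ≤ R, then either γ is η-undistorted with |γ| ≤ R, or |γ| ≤ R/(1+η). Hence

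h ≤ max{ω(η), δ/(1+η)}.

We may assume that ε = δ − d/2 is positive and that the constant Cₙ in Theorem C is at least d. Take η = (ε/(2Cₙ))²⁶, so that η ≤ min(1, ε). Then ω(η) ≤ δ − ε/2 ≤ δ − η/2. Also δ/(1+η) ≤ δ − η/2, because δ ≥ 1. This proves the inequality.

For the last assertion, the function x − cₙ(x − d/2)²⁶ has maximum less than d on [d/2, d]. ∎

*Proof of Theorem B.* We begin as in [G], following Knieper's method. The limit defining I depends only on the forward endpoint of the geodesic. So it equals I for Patterson–Sullivan almost every ray c from o in Σ.

Fix ε > 0. For large t, the rays with |dist(ô, f(c(t))) − It| ≤ εt have measure at least 1/2. Each point c(t) is within K of an orbit point. By the shadow lemma [G, §3.2], the rays with c(t) within K of a given orbit point have measure at most K′e^{−ht}. Thus at least e^{ht}/(2K′) elements satisfy

|γ|_Σ ≤ t + K and ||γ| − It| ≤ εt + K.

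Letting t → ∞ and then ε → 0 gives h ≤ Iδ, and in particular I > 0. It also gives h ≤ Iω(η) for every η > I⁻¹ − 1. Apply Theorem C and let η decrease to I⁻¹ − 1. ∎

## 5. Proof of Theorem D

We use reflection groups in necklaces of balls, in the spirit of [GLT]. Fix σ with s < σ < d/2. Constants may now depend on s and σ, and o(1) refers to m → ∞. Since h ≤ δ and the construction will not depend on σ, it suffices to prove liminf h ≥ s and limsup δ ≤ σ.

**The groups.** For a large even m, put

N = ⌈m^{(d−2s)/(2s−1)}⌉, ε = 1/(√2·mN).

Divide [0,1]ᵈ into mᵈ equal cubes, and take a Hamiltonian cycle through face-adjacent cubes. In each cube, join the centres of the entry and exit faces by a segment or a quarter circle.

Divide each segment into N equal parts. Replace each quarter circle by ⌈πN/4⌉ chords of length √2ε, inscribed in a nearby circular arc with the same endpoints. We obtain a closed polygon with sides of length √2ε and exterior angles o(1). Its vertices c₁, …, c_Q number Q ≍ Nmᵈ ≍ ε^{−2s}.

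Consecutive open balls B_j = B(c_j, ε) meet orthogonally, and all other pairs have disjoint closures. By Poincaré's polyhedron theorem, the inversions r_j in their boundaries generate a convex cocompact group G, isomorphic to the reflection group of a right-angled Q-gon. Write ‖·‖ for its word length. We use the standard fact that v∞ ∈ B_j if and only if ‖r_jv‖ < ‖v‖.

**The entropy.** The Cayley graph of G is the 1-skeleton of a tiling of a plane Σ by quadrilaterals. Choose a torsion-free finite-index subgroup Γ such that S = Σ/Γ is orientable.

Let ô = (0,1) in the upper half-space. Then L := max_j dist(ô, r_jô) = 2 log(1/ε) + O(1). Choose a smooth Γ-equivariant map f sending each vertex w to wô, and each edge to a curve of length at most L+1. Give S the pullback of the hyperbolic metric plus a small Riemannian metric. Then f is 1-Lipschitz and the edges have length at most L+2.

Words whose consecutive letters are distinct and do not commute represent distinct elements of G. Hence h ≥ log(Q−3)/(L+2), and this tends to s.

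**The critical exponent.** For v ≠ 1, write |v′(x)| = ρ_v²/|x − v⁻¹∞|². Then ρ_{wv}² = |w′(v∞)|ρ_v². The height of vô is at most ρ_v², so e^{−dist(ô,vô)} ≤ ρ_v². It therefore suffices to find k such that, for large m,

$$Z_k:=\sup_{v\ne1}\ \sum_{\|w\|=k,\ \|wv\|=k+\|v\|}|w'(v\infty)|^\sigma<1 .$$

Indeed, this makes Σρ_v^{2σ} converge, so that δ ≤ σ.

A ball of radius r contains at most Cr/ε centres if ε ≤ r ≤ 1/m, and at most CQrᵈ centres if r ≥ 1/m. Since 1 < 2σ < d, dyadic summation gives, for Λ ≥ 1 and x ∈ ⋃B_j,

$$\sum_{|x-c_j|\ge\Lambda\varepsilon}\Big(\frac{\varepsilon}{|x-c_j|}\Big)^{2\sigma}\le C\Lambda^{1-2\sigma}+CQ\varepsilon^{2\sigma}=C\Lambda^{1-2\sigma}+o(1).\tag{4}$$

Write each w in the sum defining Z_k as a reduced word r_{j_k}⋯r_{j₁}. Put x₀ = v∞ and x_l = r_{j_l}x_{l−1}. Each x_{l−1} lies in some ball but not in B_{j_l}, and

$$|w'(x_0)|=\prod_l\big(\varepsilon/|x_{l-1}-c_{j_l}|\big)^2 .$$

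By (4), the words with some |x_{l−1} − c_{j_l}| ≥ Λε contribute at most kC^k(Λ^{1−2σ} + o(1)).

The other words involve only balls centred within k(Λ+1)ε of x₀. Fix k and Λ, let m → ∞ with an arbitrary choice of v for each m, and rescale by 1/ε. Along a subsequence, and after isometries, x₀ converges to a point x. The balls converge to the straight chain of unit balls centred on √2ℤ ⊂ ℝ ⊂ ℝᵈ. Let G₀ be the reflection group of this chain.

In the limit, w⁻¹∞ lies on ℝ, hence within 1/√2 of a centre. No ball B_j contains both w⁻¹∞ and v∞, since that would give ‖wv‖ ≤ ‖w‖ + ‖v‖ − 2. Thus |x − w⁻¹∞| ≥ 1 − 1/√2 > 1/4 in the limit. By translation invariance of the chain, the limiting contribution of these words is at most

$$\sum_{w\in G_0,\ \|w\|=k}\frac{\rho_w^{2\sigma}}{\max(1/4,|x-w^{-1}\infty|)^{2\sigma}}\le C\tau_k,
\qquad \tau_k=\sum_{\substack{w\in G_0,\ \|w\|=k\\ w^{-1}\infty\in[0,\sqrt2)}}\rho_w^{2\sigma}.$$

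Letting Λ → ∞ gives limsup_m Z_k ≤ Cτ_k.

In the vertical half-plane over ℝ, the region of height greater than 1 lies in a fundamental domain of G₀. So its images under the elements w⁻¹ ≠ 1 are disjoint discs, tangent to ℝ at w⁻¹∞, of diameter ρ_w² ≤ 1. Only O(2^l) of those tangent to [0, √2) have diameter comparable to 2^{−l}. Since σ > 1, the series Στ_k converges. Hence Cτ_k < 1 for some k, which completes the proof. ∎
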